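\documentclass[graybox]{svmult}

\usepackage{mathptmx}
\usepackage{amsmath, amssymb, bbm}

\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\one}{{\mathbbm 1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title*{Scaling limit theorems for the parabolic Anderson model with an arbitrary bounded potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Scaling limits for bounded potentials}
\institute{}
\maketitle

\abstract{We study the spatial spread of the solution of $\partial_t u=\Delta u+\xi u$ on $\Z^d$, $d\ge2$, started
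from a unit mass at the origin. The potential $\xi$ is i.i.d., bounded and not constant, and nothing else is assumed
about its law. We show that every scaling limit of the normalised solution, along any sequence of times, is a point
mass at $\Theta Y$. Here $Y$ has density proportional to $e^{-\alpha(y)}$, where $\alpha$ is the Lyapunov norm, and $\Theta$
is an independent scalar. Outside a set of times of logarithmic density zero one can achieve $\Theta=1$, and this
scaling limit theorem also holds almost surely in logarithmic average. An example shows that the exceptional times
cannot be removed.}

\section{Introduction and main results}

\subsection{Overview and background}

Let $(\xi(z)\colon z\in\Z^d)$ be independent and identically distributed. The \emph{parabolic Anderson model} is the
problem
$$\partial_t u(t,z)=\Delta u(t,z)+\xi(z)u(t,z),\qquad u(0,z)=\one_0(z),$$
where $\Delta f(z)=\sum_{y\sim z}[f(y)-f(z)]$. Its nonnegative solution has total mass $U(t)=\sum_z u(t,z)$. On the
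spatial scale $r>0$ the position of this mass is described by
$$\nu_t^r=\sum_{z\in\Z^d}\frac{u(t,z)}{U(t)}\,\delta(z/r),$$
a random element of the space $\cM(\R^d)$ of probability measures. Here $\delta(x)$ is the Dirac measure at $x$.

Lacoin and M\"orters \cite{LM12} proved that, for exponentially distributed potentials and $r_t=t/\log\log t$, the
measure $\nu_t^{r_t}$ converges in law to $\delta(Y)$, where $Y$ has density proportional to $e^{-|y|_1}$. In their
concluding remarks they ask for the formulation of a scaling limit theorem for \emph{bounded} potentials.

Their theorem has since been sharpened and extended to other unbounded potentials. Sidorova and Twarowski \cite{ST14}
and Fiodorov and Muirhead \cite{FM14} treat Weibull tails. Biskup, K\"onig and dos Santos \cite{BKS18} treat
double-exponential tails, using the eigenvalue statistics of \cite{BK16}. In each case the limit is the same, and the
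proof starts from a smoothness assumption on the tail of $\xi(0)$.

For potentials bounded from above, Biskup and K\"onig \cite{BK01} found the leading order of $\log U(t)$ under a scaling
assumption on the tail. The continuum analogue is the subject of Sznitman's book \cite{Sz98}. For the walk among hard
Bernoulli obstacles, Ding and Xu \cite{DX19, DX20} proved localisation in one island, whose distance from the origin is
$t$ up to powers of $\log t$; see also \cite{DFSX21}. They leave open the order of this distance and the limit law of
the principal eigenvalue.

In this paper we answer the question of Lacoin and M\"orters in dimensions $d\ge2$ for all bounded potentials, with no
condition on the tail. The law of $\xi(0)$ may have atoms and gaps, and its tail may be arbitrarily thin or irregular.
In this generality $\nu_t^{r_t}$ need not have a nontrivial limit for any $r_t$. We show that the only obstruction is a
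random dilation, and that it occurs only at a negligible set of times.

\subsection{Statement of results}

Throughout, $d\ge2$ and $\xi(0)$ is bounded and not almost surely constant. Adding a constant to $\xi$ does not change
$\nu_t^r$, so we assume $\operatorname{ess\,sup}\xi(0)=0$ and write $V=-\xi\in[0,b]$.

Let $(X_s)$ be the random walk with generator $\Delta$, let $\tau_z$ be its hitting time of $z$, and put
$$e(x,z)=\mathbb E_x\Big[\exp\Big\{-\int_0^{\tau_z}V(X_s)\,ds\Big\}\one\{\tau_z<\infty\}\Big].$$
Zerner's shape theorem \cite{Ze98}, applied to the jump chain and the bounded potential $\log(1+V/2d)$, gives a
deterministic norm $\alpha$ on $\R^d$, the \emph{Lyapunov norm}, such that almost surely
\begin{equation}\label{shape}
-\log e(0,z)=(1+o(1))\,\alpha(z)\qquad\mbox{as }z\to\infty.
\end{equation}
Let $\kappa$ be the volume of its unit ball, and let $Y$ have the density $e^{-\alpha(y)}/(\kappa\,d!)$. We write
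$\Rightarrow$ for convergence in law.

\begin{theorem}[Form of all scaling limits]\label{all}
Let $t_k\to\infty$ and $r_k>0$ be arbitrary. Along a subsequence,
$$\nu_{t_k}^{r_k}\Rightarrow\delta(\Theta Y)$$
as random probability measures on the one-point compactification of $\R^d$, where $\Theta\in[0,\infty]$ is a random
variable independent of $Y$.
\end{theorem}

At most times the factor $\Theta$ can be dropped. A set $\cT\subset[1,\infty)$ has \emph{logarithmic density one} if
$\int_1^t\one_{\cT}(s)\,ds/s\sim\log t$.

\begin{theorem}[Scaling limit theorem]\label{main}
There are a deterministic set $\cT$ of logarithmic density one and deterministic functions $r_t$ and $E_t$, with
$r_t=t^{1-o(1)}$ and $r_t=o(t)$, such that
$$\Big(\nu_t^{r_t},\ \frac{\log U(t)+tE_t}{r_t}\Big)\Rightarrow\big(\delta(Y),X\big)\qquad\mbox{as }t\to\infty,\ t\in\cT.$$
Here $X$ is independent of $Y$ and has distribution function $\exp\{-\kappa\,d!\,e^{-x}\}$.
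\end{theorem}

\begin{remark}\label{unique}
The scale $r_t$ is $t$ times the spacing of the quantiles of a principal eigenvalue, see Section~\ref{se.main}. If, for
some other scale function $s_t$, the measures $\nu_t^{s_t}$ converge in law in $\cM(\R^d)$ as $t\to\infty$, then the limit is
$\delta(cY)$ for a constant $c\ge0$. To see this, take a limit point $c$ of $r_t/s_t$ along $\cT$.
\end{remark}

The limit law can also be observed in a single realisation of the potential.

\begin{theorem}[Almost sure scaling limit theorem]\label{surely}
Almost surely, for every bounded continuous $\Phi\colon\cM(\R^d)\to\R$,
$$\lim_{t\to\infty}\frac1{\log t}\int_1^t\Phi(\nu_s^{r_s})\,\frac{ds}s=\EE\,\Phi(\delta(Y)).$$
\end{theorem}

Neither the random factor in Theorem~\ref{all} nor the exceptional set in Theorem~\ref{main} can be avoided.

\begin{theorem}[Exceptional times exist]\label{example}
For every $d\ge2$ there is a bounded potential for which no scale function $s_t$ makes $\nu_t^{s_t}$ converge in law in
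$\cM(\R^d)$, as $t\to\infty$, to a limit other than $\delta(0)$.
\end{theorem}

\section{Proof of the main results}

\subsection{Overview}

We write $\PP$ and $\EE$ for probability and expectation over the potential, $|\cdot|$ for the maximum norm, and $B(x,\ell)$
for its lattice balls. For finite $\Omega\subset\Z^d$ let $H_\Omega=-\Delta+V$ with zero boundary conditions, and let
$\lambda(\Omega)\le\lambda_2(\Omega)$ be its two lowest eigenvalues. Ground states are nonnegative and normalised in
$\ell^2$. The letters $c,C$ denote positive constants that may change from line to line.

Given $t$, let $T$ be the power of two with $T\le\log t<2T$. Put
$$L=\lfloor\exp(T^{1/20})\rfloor,\qquad \Lambda=\{1,\dots,L\}^d,\qquad p(E)=\PP(\lambda(\Lambda)\le E).$$
The \emph{$q$-quantile} is $\inf\{E\colon p(E)\ge q\}$. Let $E^*$ be the $e^{-T/4}$-quantile. Since $p(E)\to1$ for each fixed
$E>0$, we have $E^*\to0$ as $T\to\infty$.

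As in \cite{LM12}, we use the Feynman--Kac formula
$$u(t,z)=\mathbb E_0\Big[\exp\Big\{-\int_0^tV(X_s)\,ds\Big\}\one\{X_t=z\}\Big]$$
to reduce the question to a variational problem. It is to minimise $t\lambda(Q)+\alpha(z_Q)$ over translates $Q$ of $\Lambda$,
where $z_Q$ is the position of $Q$. Everything then depends on the local shape of $p$, which is the subject of our main
estimate.

A function on $(-\infty,x_*)$ is \emph{absolutely monotone} if it and all its derivatives are nonnegative. By Bernstein's
theorem these are exactly the functions $\int_{[0,\infty)}e^{\tau x}\varpi(d\tau)$ with $\varpi$ a measure. They are log-convex,
and the class is closed under mixtures and finite pointwise limits.

\begin{proposition}\label{key}
Along a sequence $T\to\infty$ let $E\in\R$, $a\ge e^{-T}$ and $q\in[e^{-4dT},e^{-T/3}]$ depend on $T$. Suppose that
$p(E+xa)/q$ converges to a nondecreasing function $\mu(x)\in[0,\infty]$ at its continuity points. Then $\mu$ is absolutely
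monotone on $(-\infty,x_*)$, where $x_*=\sup\{x\colon\mu(x)<\infty\}$.
\end{proposition}

The reason is that, for $d\ge2$, the rim of an island contains many sites whose influence on the eigenvalue is a small
multiple of $a$. Their contributions are nearly additive, and the distribution function of a sum of many small
independent terms is locally exponential. The main difficulty is to choose such sites without biasing their values.

Proposition~\ref{key} leads directly to Theorem~\ref{all}. It also implies that the spacing of the quantiles of $p$ can
decrease only slowly. As the spacing is bounded, it is then nearly constant most of the time, which gives
Theorem~\ref{main}.

Section~\ref{se.aux} collects elementary facts and Section~\ref{se.upper} bounds Green's functions.
Proposition~\ref{key} is proved in Section~\ref{se.tail} and the variational problem is studied in Section~\ref{se.vari}.
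The four theorems are proved in Sections~\ref{se.all} to~\ref{se.example}.

\subsection{Auxiliary results}\label{se.aux}

Fix $0\le b_0<b_1$ such that $\{V(0)\le b_0\}$, $\{b_0\le V(0)<b_1\}$ and $\{V(0)\ge b_1\}$ all have positive probability. If
$V(0)$ has an atom at zero we take $b_0=0$; otherwise its support accumulates at zero and the choice is again possible.

A site with $V\ge b_1$ is a \emph{trap}. A site $x$ is \emph{free} if $x_1$ is even, $x$ and $x+e_1$ lie in $\Lambda$, $V(x)\ge b_0$,
and $x+e_1$ is a trap. Given the set of free sites and the potential elsewhere, the values at the free sites are
independent, with the nondegenerate law of $V(0)$ conditioned on $V(0)\ge b_0$. The name is borrowed from Bourgain and
Kenig \cite{BoK05}, who also reserve sites for later resampling.

If $\phi$ is the ground state in a cube for a potential with values in $[0,b+1]$, the eigenvalue equation gives
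\begin{equation}\label{harnack}
\phi(x')\le(2d+b+1)\,\phi(x)\qquad\mbox{for neighbours $x,x'$ in the cube.}
\end{equation}

\begin{lemma}\label{basic}
Let $B$ be a cube of side $\ell$, let $1\le k\le\ell$ and $E\in\R$. Then
\begin{align}
\PP\big(\lambda(B)\le E+\ell^{-d}e^{-Ck}\big)&\le C\ell^d\big(\PP(\lambda(B)<E)+e^{-ck^d}\big),\label{wegner}\\
\PP(\lambda_2(B)\le E)&\le\PP(\lambda(B)\le E)^2.\label{bk}
\end{align}
\end{lemma}

\begin{proof}
Except with probability $\ell^de^{-ck^d}$, every subcube of side $k$ contains a trap. By \eqref{harnack} some trap $x$ then has
$\phi(x)^2\ge\ell^{-d}e^{-Ck}$. Replacing $V(x)$ by a value at most $b_0$ lowers $\lambda(B)$ by at least $(b_1-b_0)\phi(x)^2$.
Summing over $x$ gives \eqref{wegner}.

The positive and negative parts of a second eigenfunction have disjoint supports, and both have Rayleigh quotient at
most $\lambda_2(B)$. So $\lambda_2(B)\le E$ implies two disjoint occurrences of $\{\lambda(B)\le E\}$. Now \eqref{bk} follows from
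the van den Berg--Kesten--Reimer inequality, which holds for general product measures \cite{AGH18}.
\end{proof}

Put $\delta_T=\exp(-T^{2/3})$. Taking $k=\lceil T^{3/5}\rceil$ in \eqref{wegner} we get, for large $T$,
\begin{equation}\label{crude}
p(E-\delta_T)\ge cL^{-d}p(E)\qquad\mbox{whenever }p(E)\ge e^{-4dT}.
\end{equation}

\begin{lemma}[Sums of small terms]\label{sums}
For all $A,\eta>0$ there is $\eps>0$ with the following property. Let $\Sigma$ be a finite sum of independent variables $X_i$,
with distribution function $F$ and variance $\sigma^2\ge1/\eps$. Suppose each $X_i$ takes values in an interval of length at most
$\min\{\eps,A\sqrt{\operatorname{Var}X_i}\}$. Then for every $y_*$ there are $\tau\ge0$ and $c_*\in\{0,F(y_*)\}$ such that
$$\big|F(y)-c_*e^{\tau(y-y_*)}\big|\le\eta F(y_*)\qquad\mbox{for }y_*-1/\eta\le y\le y_*-\eta.$$
\end{lemma}

\begin{proof}
Let $\eps\to0$ along a sequence and put $w=\EE\Sigma-y_*$. Passing to a subsequence leaves three cases.

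If $w/\sigma$ is bounded above, the central limit theorem gives the claim with $\tau=0$.

If $w/\sigma\to\infty$ and $w/\sigma^2$ is bounded, tilt by $e^{-\tau\Sigma}$ so that the mean becomes $y_*$. Then
$\tau\sim w/\sigma^2$ and the tilted variance is $(1+o(1))\sigma^2$. By the Berry--Esseen theorem, for bounded $y-y_*$,
$$F(y)=\EE[e^{-\tau\Sigma}]\,e^{\tau y}\Big(\frac{1+o(1)}{\tau\sigma\sqrt{2\pi}}+O(\eps/\sigma)\Big),$$
and the claim follows.

If $w/\sigma^2\to\infty$, we use an exchangeable pair, as in Stein's method. Let $f(x)=(y_*-\eps-x)_+^2$ and let $X_i'$ be
independent copies. Taylor's formula gives
$$0=\sum_i\EE\big[f(\Sigma+X_i'-X_i)-f(\Sigma)\big]\le-2w\,\EE(y_*-\eps-\Sigma)_++A^2\sigma^2F(y_*).$$
Hence $F(y_*-\eta)\le o(1)F(y_*)$, and we take $c_*=0$.
\end{proof}

\subsection{Upper bounds}\label{se.upper}

For $E<\lambda(\Omega)$ let $G^E_\Omega=(H_\Omega-E)^{-1}$. Its entry $G^E_\Omega(x,z)$ is the sum of $\prod_i(2d+V(x_i)-E)^{-1}$ over
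nearest neighbour paths $(x_i)$ from $x$ to $z$ in $\Omega$. It increases with $E$ and $\Omega$, and is at most
$1/(\lambda(\Omega)-E)$. Put $L'=\lfloor L^{2/3}\rfloor$.

\begin{lemma}\label{green}
Let $0<\eps<1/2$. For large $T$ there is an event $\cG$ with $\PP(\cG^{\rm c})\le e^{-5dT}$ on which the following hold for
all $\Omega\subset B(0,e^{3T})$.
\begin{itemize}
\item[(a)]\ If $E\le E^*$ and $\lambda(\Omega)\ge E+e^{-3T}$, then $G^E_\Omega(x,z)\le e^{L-(1-\eps)\alpha(z-x)}$.
\item[(b)]\ If $\lambda(\Omega)\le E^*$, some $\Omega'\subset\Omega$ of diameter at most $L'$ has
$\lambda(\Omega')\le\lambda(\Omega)+e^{-3T}$.
\item[(c)]\ If $\lambda(\Lambda)\le E^*$, every segment of $L'$ sites of $\Lambda$ in direction $e_1$ contains a free site at
which the ground state is at most $e^{-2T}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use a multiscale induction in the style of \cite{FS83, DK89}.

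\emph{Step 1: a deterministic bound.} Let $\beta\in[\frac12,1]$, $A\ge1$ and $\lambda(\Omega)\ge E+1/A$. Suppose that every $x\in\Omega$
outside $J$ exceptional cubes of side $C\ell$ satisfies
\begin{equation}\label{good}
G^E_{\Omega\cap B(x,\ell)}(x,z)\le e^{-\beta\alpha(z-x)}\qquad\mbox{whenever }|z-x|=\ell.
\end{equation}
Then, for large $\ell$ and $\beta'=\beta-C\ell^{-1}\log\ell$,
\begin{equation}\label{step}
G^E_\Omega(x,z)\le(Ae^{C\ell})^{J+1}e^{-\beta'\alpha(z-x)}\qquad\mbox{for all }x,z\in\Omega.
\end{equation}
Indeed, cut each path into consecutive pieces. A piece that starts in an exceptional cube runs until the last visit to
that cube. Any other piece runs until it reaches distance $\ell$ from its start, or until the path ends. Multiply the
weight of each piece by $e^{\beta'\alpha(v)}$, where $v$ is its displacement. The pieces of the second kind that reach distance
$\ell$, starting next to a given site, then have total weight at most $\frac12$. There are at most $J+1$ other pieces, each of
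total weight at most $Ae^{C\ell}$. Summing gives \eqref{step}.

\emph{Step 2: the induction.} Call $x$ \emph{$(\ell,\beta)$-good} if $\lambda(B(x,\ell))>E^*$ and \eqref{good} holds with
$\Omega=B(x,\ell)$ and $E=E^*$. Let $\ell_{k+1}=\varrho_k\ell_k$ with $\varrho_k=2^k\varrho$, and let
$$\beta_0=1-\eps/3,\qquad \beta_{k+1}=\beta_k-C\big(\varrho_k^{-1}+\ell_k^{-1}\log\ell_k\big).$$
For large integers $\varrho,\ell_0$ all $\beta_k$ exceed $1-2\eps/3$. Let $p_k$ be the probability that $B(0,\ell_k)$ contains a site
that is not $(\ell_k,\beta_k)$-good.

For $\ell_0\le\ell\le\sqrt L$, apply \eqref{wegner} with subcubes of side $\lceil(\log\ell)^{2/3}\rceil$. Since
$\PP(\lambda(\Lambda)<E^*)\le e^{-T/4}$, we obtain $\lambda(B(0,2\ell))\ge E^*+\ell^{-d-1}$ except with probability $1/\ell$. Goodness of
sites more than $2\ell_k$ apart is independent. So \eqref{step} with $J=1$ yields
$$p_{k+1}\le C\varrho_k^{2d}p_k^2+1/\ell_{k+1}\qquad\mbox{as long as }\ell_{k+1}\le\sqrt L.$$
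This recursion preserves the bound $p_k\le\eta(\ell_0/\ell_k)^{1/2}$, provided $\eta$ is small in terms of $\varrho$ and
$\ell_0\ge2/\eta$.

To start it, note that $e(x,z)\ge e(x,x')e(x',z)$, and that $e(x,x')\ge1/(2d+b)$ for neighbours. Applying \eqref{shape} at
finitely many starting points, we find that with probability tending to one as $\ell_0\to\infty$,
$$e(x,z)\le e^{-(1-\eps/6)\alpha(z-x)}\qquad\mbox{for all }|x|\le\ell_0,\ |z-x|=\ell_0.$$
Moreover $G^0_{B(x,\ell_0)}(x,z)\le C\ell_0^2\,e(x,z)$ and $E^*\to0$. Hence $p_0\le\eta$ if first $\ell_0$ and then $T$ is large.

\emph{Step 3: conclusion.} Choose $\ell=\ell_k\in[L^{1/3},L^{1/2}]$ and put $\ell'=T^2\ell$. Let $\cG$ be the event that, for each
$x\in B(0,e^{3T})$, the sites of $B(x,\ell')$ that are not $(\ell,\beta_k)$-good are covered by $T$ cubes of side $C\ell$, and that
every segment of $\ell$ sites of $\Lambda$ in direction $e_1$ contains a free site. Then
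$$\PP(\cG^{\rm c})\le e^{CT}\big(CT^{2d}\ell^{-1/2}\big)^T+L^de^{-c\ell}\le e^{-5dT}.$$
For (a), apply \eqref{step} in $\Omega\cap B(x,\ell')$ with $J=T$ and $A=e^{3T}$. This gives \eqref{good} at scale $\ell'$, with rate
$\beta_k-o(1)$, for every $x\in\Omega$. Now apply \eqref{step} at scale $\ell'$ with $J=0$.

If $\lambda(\Omega)\le E^*$, then by \eqref{good} a ground state is at most $e^{-c\ell}$ at every good site. Restricting it to the other
sites changes its Rayleigh quotient by at most $e^{-3T}$, and their connected components have diameter at most $CT\ell$. This
proves (b). Every segment of $L'$ sites contains $\ell$ consecutive good sites, which proves (c).
\end{proof}

\subsection{The lower tail of the principal eigenvalue}\label{se.tail}

We now prove Proposition~\ref{key}. It suffices to treat the half-line to the left of a continuity point $x_0<x_*$ with
$\mu(x_0)>0$. After an affine change of variable we may assume that
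\begin{equation}\label{standing}
a\ge ce^{-T},\qquad cq\le p(E)\le p(E+a)\le Cq,
\end{equation}
and we must prove absolute monotonicity on $(-\infty,0)$. Put
$$E'=E+a,\qquad E''=E+a/2,\qquad K=\lfloor\sqrt T\rfloor,\qquad\QQ=\PP(\,\cdot\mid\lambda(\Lambda)\le E).$$
Note that $E'\le E^*$. In this section all operators act on $\Lambda$. We write $H_{\tilde V}$ and $\lambda(\tilde V)$ for the operator and
its lowest eigenvalue when the potential is $\tilde V$. For $V$ itself we write $H$ and $\lambda$, and $\phi$ for the ground state. The
norm of $\ell^2(S)$ is $\|\cdot\|_S$.

Let $\cR$ be the event that the second eigenvalue exceeds $E'$ even after $V$ is replaced by $\min\{V,b_0\}$ on any set of at
most $8K$ sites. A union bound and \eqref{bk} give
$$\PP(\cR^{\rm c})\le(CL^d)^{8K}p(E')^2=o(p(E)).$$
Thus $\QQ(\cR\cap\cG)\to1$, where we take $\eps=1/4$ in Lemma~\ref{green}.

\begin{lemma}[A Poincar\'e inequality]\label{poincare}
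Let $V\in\cR$. Let $\tilde V$ differ from $V$ on at most $4K$ free sites, where it has values in $[b_0,b+1]$. Suppose
$\tilde\lambda=\lambda(\tilde V)\le E''$, with ground state $\psi$. For every set $S$ of at most $4K$ free sites and every $f$ there is
$\vartheta\in\R$ with
\begin{equation}\label{star}
\|f-\vartheta\psi\|_S^2+a\|f-\vartheta\psi\|^2\le C_0\,\la f,(H_{\tilde V}-\tilde\lambda)f\ra.
\end{equation}
If $f\perp\psi$, then also $(E'-\tilde\lambda)\vartheta^2\le\la f,(H_{\tilde V}-E')f\ra$. The constant $C_0\ge1$ depends only on $d,b,b_0,b_1$.
\end{lemma}

\begin{proof}
We may assume $0\ne f\perp\psi$. Let $S'=S+e_1$, which consists of traps. By the definition of $\cR$, the form of
$H_{\tilde V}-E'-(b_1-b_0)\one_{S'}$ is positive at some vector in the span of $f$ and $\psi$. It is negative at $\psi$, so this vector
can be taken as $g=f-\vartheta\psi$. Thus
$$\la f,(H_{\tilde V}-E')f\ra\ge(E'-\tilde\lambda)\vartheta^2+(b_1-b_0)\|g\|_{S'}^2.$$
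Adding $(E'-\tilde\lambda)\|f\|^2$ to both sides gives \eqref{star} with $S'$ in place of $S$. To pass to $S$, use \eqref{harnack} and the
identity
$$\la f,(H_{\tilde V}-\tilde\lambda)f\ra=\sum_{\{x,x'\}}\psi(x)\psi(x')\Big(\frac{g(x)}{\psi(x)}-\frac{g(x')}{\psi(x')}\Big)^2,$$
where the sum runs over the edges of $\Lambda$.
\end{proof}

The next lemma finds many free sites whose influence is small but of order $a$. It relies on $d\ge2$.

\begin{lemma}[Many weak sites]\label{weak}
For all $\eta,\gamma>0$ there is $\gamma'>0$ such that, for every fixed $N$,
$$\limsup_{T\to\infty}\QQ\big(\mbox{fewer than $N$ free sites satisfy }\gamma'a\le\phi^2\le\gamma a\big)\le\eta.$$
\end{lemma}

\begin{proof}
Let $k$ be a large integer. Given $V$, choose $z$ with probability $\phi(z)^2$. For $1\le i\le2N$, the $i$th \emph{tube} has as
its cross-section the $(d-1)$-dimensional cube of side $k$ with corner $(z_2+ik,z_3,\dots,z_d)$. Its first coordinate runs from
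$z_1$ to the more distant face of $\Lambda$. Call a tube \emph{empty} if none of its free sites has $\gamma'a\le\phi^2\le\gamma a$. By
Markov's inequality it suffices to show that each tube is empty with probability at most $\eta/2+o(1)$, for $k$ and $\gamma'$
independent of $i$ and $N$.

The sum of $\phi^2$ over traps and boundary sites is at most $C\lambda=o(1)$. By \eqref{harnack} we may therefore assume that $z$ is
at distance more than $10Nk$ from these sites. We may also assume $V\in\cR\cap\cG$.

Suppose the tube is empty. By Lemma~\ref{green}(c) it contains a free site with $\phi^2<\gamma'a$. Let $x$ be one in the
earliest possible layer. Let $B$ be the union of the $k^d$ pairs $\{x',x'+e_1\}$ with $x'$ in the $k$ even layers of the tube that
precede $x$. By \eqref{harnack}, $\phi^2\le e^{Ck}\gamma'a$ on $B$. For small $\gamma'$ it follows that $B$ contains no free site.

For fixed $B$, the absence of free sites is a decreasing event of probability at most $e^{-ck^d}$. By Harris' inequality there
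is a Markov kernel, acting on the values in $B$ and only increasing them, that sends the law conditioned on this event to
the unconditioned law. Let $V'\ge V$ be the result of applying it, with eigenvalue $\lambda'$ and ground state $\phi'$. Then
$$\cQ:=\la\phi',(H-\lambda)\phi'\ra\le\lambda'-\lambda\le b\|\phi\|_B^2\le e^{Ck}\gamma'a.$$
Choose $\gamma'$ small in terms of $k$ and $\gamma$. Then $\lambda'\le E'$, and \eqref{star}, applied to $V$, $f=\phi'$ and a single
free site, holds with $\vartheta$ close to one. This has two consequences.

First, the free sites of the tube that precede $B$ have $\phi'^2>\gamma a/2$, while $\phi'(x)^2\le\gamma a/2$. So the first free site of
$V'$ in the tube with $\phi'^2\le\gamma a/2$ lies in $B$ or in the layer of $x$. Hence $(V',z)$ determines $B$ up to $k+1$
possibilities.

Second, $\la\phi,\phi'\ra\ge\frac12$, and so \eqref{harnack} gives
$$\cQ\le\lambda'-\lambda=\frac{\la\phi,(V'-V)\phi'\ra}{\la\phi,\phi'\ra}\le e^{Ck}\phi(x)\phi'(x).$$
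Together with $|\phi'(x)-\vartheta\phi(x)|^2\le C_0\cQ$ this gives $\phi'(x)\ge e^{-Ck}\phi(x)$. By \eqref{harnack} the same bound holds
on $B$. Outside $B$ the ratio $g=\phi'/\phi$ satisfies
$$\sum_{v'\sim v}\phi(v')\big(g(v')-g(v)\big)=-(\lambda'-\lambda)\phi'(v)\le0,$$
so $g$ attains its minimum in $B$. Therefore $\phi(z)^2\le e^{Ck}\phi'(z)^2$.

Summing over $z$ and $B$, the probability that the tube is empty is at most
$$(k+1)\,e^{Ck-ck^d}\,p(E')/p(E)+o(1).$$
By \eqref{standing} this is small for large $k$, because $d\ge2$.
\end{proof}

We next show that weak sites act additively. Fix $h\ge1$, an integer $m$ and $0<\gamma_1<\gamma_2$. Implicit constants in
$O(\cdot)$ may depend on these. Assume that
\begin{equation}\label{setting}
\begin{gathered}
V\in\cR,\qquad E-ha\le\lambda\le E,\\
S\mbox{ is a set of $n\le2K$ free sites on which }\gamma_1a\le\phi^2\le\gamma_2a,
\end{gathered}
\end{equation}
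with $n$ large. A \emph{perturbation} is a function $W$ on $S$ with at most $m+1$ nonzero values such that $V+W\in[b_0,b]$ on
$S$. Put $I=[E-ha,E'']$.

\begin{lemma}[Additivity]\label{linear}
Assume \eqref{setting}. For each perturbation $W$ and $\zeta\in I$ there is a real $s=O(1/n)$ with
$\lambda(V+W+s\one_S)=\zeta$. Let $\phi_{W,\zeta}$ be the ground state. There are a function $y$ and numbers $g_x$, $\theta_{W,\zeta}>0$ and
$\eps_x(D)\ge1/n$, for $x\in S$ and $D\subset S$ with $|D|\le m$, with the following properties.
\begin{itemize}
\item[(a)]\ The derivative $y'$ is absolutely monotone on $(-\infty,E'')$. On $I$ we have $1/C_h\le y'\le C_h$ and
$\theta_{0,\zeta}^{-2}=y'(\zeta)+O(1/n)$, where $C_h$ depends only on $h$.
\item[(b)]\ We have $0\le g_x\le C_1$ and $1+g_xW(x)\ge1/C_1$, where $C_1\ge1$ depends only on $d,b,b_0,b_1$. If $W$ vanishes
outside $D\cup\{x\}$, then
$$\phi_{W,\zeta}(x)=\theta_{W,\zeta}\,\frac{\phi(x)}{1+g_xW(x)}\,\big(1+O(\eps_x(D))\big),$$
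and resetting $W(x)$ to zero changes $\theta_{W,\zeta}^{-2}$ by $O(\eps_x(D))$.
\item[(c)]\ If $W$ vanishes outside $D$, then
$$s\|\phi\|_S^2=y(\zeta)-\sum_{x\in D}\frac{W(x)\phi(x)^2}{1+g_xW(x)}+O\Big(a\sum_{x\in D}\eps_x(D)\Big).$$
\item[(d)]\ For each $D$ we have $\sum_{x\in S}\eps_x(D)^2=O(1)$. The average of $\sum_{x\in D}\eps_x(D)^2$ over all $m$-subsets $D$
is $O(1/n)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: the function $y$.} Let $\mathcal H=\{f\colon\sum_Sf\phi=0\}$. We claim that the form of $H$ is at least $E''+a/4$ on
unit vectors of $\mathcal H$. Write such a vector as $v=\beta\phi+f$ with $f\perp\phi$, and assume $\la v,Hv\ra\le E'$. By
Lemma~\ref{poincare},
$$(\beta+\vartheta)^2\|\phi\|_S^2\le\|f-\vartheta\phi\|_S^2=O(a),$$
so $\vartheta=-\beta+O(n^{-1/2})$. The same lemma gives $\la v,(H-E')v\ra\ge(E'-\lambda)(\vartheta^2-\beta^2)\ge-O(an^{-1/2})$, which proves
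the claim.

Define $y(\zeta)=-\min\{\la f,(H-\zeta)f\ra\colon f\in\phi+\mathcal H\}$. Let $\zeta_k\ge E''+a/4$ be the eigenvalues of the compression
of $H$ to $\mathcal H$, and let $\beta_k$ be the inner products of $\phi$ with its eigenvectors. Completing the square gives
\begin{align*}
y(\zeta)&=\zeta-\lambda+(\zeta-\lambda)^2\sum_k\frac{\beta_k^2}{\zeta_k-\zeta},\\
y'(\zeta)&=1-\sum_k\beta_k^2+\sum_k\beta_k^2\Big(\frac{\zeta_k-\lambda}{\zeta_k-\zeta}\Big)^2.
\end{align*}
As $\sum_k\beta_k^2\le1$, this proves the claims about $y'$ alone.

\emph{Step 2: reduction to a matrix on $S$.} By Step 1, $\lambda(\Lambda\setminus S)\ge E''+a/4$. For $\zeta\in I$, each $f\in\R^S$
therefore has a unique extension solving $Hf=\zeta f$ outside $S$. It minimises the form of $H-\zeta$ among all extensions. Write
the minimum as $\la f,M(\zeta)f\ra$; the matrix $M(\zeta)$ is a Schur complement. The squared norm of the extension is
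$\la f,\Pi(\zeta)f\ra$, where $\Pi=-M'$. By the path expansion, the entries of $\Pi$ are nonnegative and increase with $\zeta$.

Let $\phi_S$ be the restriction of $\phi$. Then $M(\lambda)\phi_S=0$ and $\la\phi_S,\Pi(\lambda)\phi_S\ra=1$. The spectral theorem on
$\Lambda\setminus S$ gives $\la\phi_S,\Pi(E'')\phi_S\ra=O(1)$. Let $\pi(x)$ be the row sums of $a\Pi(E'')$, and put
$J=M(\lambda)-M(\zeta)$. We obtain
\begin{equation}\label{rows}
\sum_{x\in S}\pi(x)=O(1),\qquad\sum_{x'\in S}\big(|J(x,x')|+a\Pi(\zeta)(x,x')\big)=O(\pi(x)).
\end{equation}

Let $A=M(\zeta)+W$ and let $-s$ be its lowest eigenvalue. Then $\lambda(V+W+s\one_S)=\zeta$. By \eqref{rows},
$\|A\phi_S\|^2+|\la\phi_S,A\phi_S\ra|=O(a)$.

Suppose $0\le s\le1/(2C_0)$. Lemma~\ref{poincare}, applied to $V+W+s\one_S$, shows that the other eigenvalues of $A$ are at least
$1/(2C_0)$. So the component of $\phi_S$ orthogonal to the lowest eigenvector has squared norm $O(a)$. Since
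$\|\phi_S\|^2\ge\gamma_1na$, it follows that
\begin{equation}\label{coercive}
s=O(1/n),\qquad \la f,Af\ra\ge\|f\|^2/(4C_0)\quad\mbox{for }f\perp\phi_S.
\end{equation}
In particular $s$ never equals $1/(2C_0)$. It is continuous on the connected set of pairs $(W,\zeta)$ and vanishes at
$(0,\lambda)$, so it is always smaller than $1/(2C_0)$. If $s<0$, then $A$ dominates the matrix belonging to $\min\{W,0\}$ and
$\max\{\zeta,\lambda\}$, for which $s\ge0$. Also $-s\le\la\phi_S,A\phi_S\ra/\|\phi_S\|^2$. Thus \eqref{coercive} holds in all cases.

\emph{Step 3: expansion.} Let $\Gamma_A$ be the inverse of the compression of $A$ to $\phi_S^\perp$, extended by zero. Put
$\Gamma=\Gamma_{M(\lambda)}$, $g_x=\Gamma(x,x)$ and
$$\eps_x(D)=\frac1n+\sum_{x'\in S}|\Gamma(x,x')|\,\big(\pi(x')+\one\{x'\in D\setminus\{x\}\}\big).$$
The columns of $\Gamma$ have norm at most $4C_0$, so (d) follows from \eqref{rows}. Testing \eqref{coercive} for
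$A=M(\lambda)+w\one_x$ on $\Gamma\one_x$ gives $g_x+wg_x^2\ge g_x/(4C_0(4d+b))$. This proves the bounds on $g_x$.

The vector $F=\phi_S-\Gamma_AA\phi_S$ minimises the form of $A$ on $\phi_S+\phi_S^\perp$, and $\|F-\phi_S\|^2=O(a)$. The lowest
eigenvector of $A$ is $\tilde F=\phi_S-\Gamma_{A+s}A\phi_S$, and $\|\tilde F-F\|=O(\sqrt a/n)$. Define $\theta_{W,\zeta}$ by
$\phi_{W,\zeta}=\theta_{W,\zeta}\tilde F$ on $S$. Then
\begin{equation}\label{two}
\theta_{W,\zeta}^{-2}=\la F,\Pi(\zeta)F\ra+O(1/n),\qquad s\|\phi_S\|^2=-\la F,AF\ra+O(a/n).
\end{equation}
For $W=0$ the main terms are $y'(\zeta)$ and $y(\zeta)$, which completes (a).

Let $W$ vanish outside $D\cup\{x\}$, and write $w=W(x)$ and $\eps_x=\eps_x(D)$. From $\Gamma AF=0$ we get $F=\phi_S+\Gamma(J-W)F$.
With \eqref{rows} this gives
$$(1+g_xw)F(x)=\phi(x)\big(1+O(\eps_x)\big),$$
which is the formula in (b).

Let $A_0$ and $F_0$ be obtained by resetting $W(x)$ to zero, and let $W_0=W-w\one_x$. Then
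$$F-F_0=-wF(x)\,\Gamma_{A_0}\one_x,\qquad\Gamma_{A_0}\one_x=\Gamma\one_x+\Gamma_{A_0}(J-W_0)\Gamma\one_x.$$
The last term has norm $O(\eps_x)$. Hence $\sum_{x'}\pi(x')|F(x')-F_0(x')|=O(\sqrt a\,\eps_x)$. By \eqref{rows} and \eqref{two}, this
proves the last claim of (b). Finally,
$$\la F,AF\ra-\la F_0,A_0F_0\ra=wF(x)F_0(x)=\frac{w\phi(x)^2}{1+g_xw}+O(a\eps_x).$$
Resetting the sites of $D$ one at a time gives (c).
\end{proof}

The factor $\theta_{W,\zeta}$ depends on the energy $\zeta$. To measure the influence of a site in a way that survives resampling,
we first tune the eigenvalue to the fixed level $E''$. For a potential $V'$, consider all $\hat s\in[0,1]$ and all sets $\hat S$
of at most $2K$ free sites with $\lambda(V'+\hat s\one_{\hat S})=E''$. Take a pair with the smallest $\hat s$, breaking ties by a
fixed rule, and let $\hat\phi_{V'}$ be the ground state. If there is no such pair, put $\hat\phi_{V'}=0$.

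\begin{lemma}[Independence of the tuning]\label{tuning}
Assume \eqref{setting} and $\lambda(V+W)\le E''$. Write $\hat\phi=\hat\phi_{V+W}$, $\psi=\phi_{W,E''}$ and $\theta_W=\theta_{W,E''}$. Suppose
that $\theta_W=O(1)$ or $\|\hat\phi\|_S^2=O(na)$. Then both hold, and
$$\hat\phi(x)=\psi(x)+O(\sqrt{a/n})\qquad\mbox{for }x\in S.$$
Moreover, for every set $S'$ of at most $K$ free sites there is $\vartheta=\theta_W+O(n^{-1/2})$ with
$\|\hat\phi-\vartheta\phi\|_{S'}^2=O(a)$.
\end{lemma}

\begin{proof}
Let $\tilde V=V+W+s\one_S$ and $v=\hat s\one_{\hat S}-s\one_S$, where $0\le\hat s\le s=O(1/n)$. We have
$$0\le\cQ:=\la\hat\phi,(H_{\tilde V}-E'')\hat\phi\ra=-\la v\hat\phi,\hat\phi\ra,\qquad\la v\hat\phi,\psi\ra=0.$$
The first relation gives $\hat s\|\hat\phi\|_{\hat S}^2\le s\|\hat\phi\|_S^2$, and so $\|v\hat\phi\|\le2s\|\hat\phi\|_S$. Both $\hat\phi$ and $\psi$ are
nonnegative unit vectors, so \eqref{star} provides $\vartheta$ with
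$$\|\hat\phi-\vartheta\psi\|^2_{S\cup\hat S}+a(\vartheta-1)^2\le2C_0\cQ.$$
Since $\cQ=-\la v\hat\phi,\hat\phi-\vartheta\psi\ra$, we get $\cQ\le8C_0s^2\|\hat\phi\|_S^2$. If $\theta_W=O(1)$, then
$\|\hat\phi\|_S^2=O(n(a+\cQ))$. So $\cQ=O(a/n)$ under either assumption, and the first claims follow.

For the last claim note that $\la\hat\phi,(H-\lambda)\hat\phi\ra\le E''-\lambda-\la W\hat\phi,\hat\phi\ra=O(a)$. Apply \eqref{star} to $V$ and
$S\cup S'$, and identify $\vartheta$ from $\|\hat\phi-\theta_W\phi\|_S^2=O(a)$.
\end{proof}

We now define a random choice of $m$ weak sites. Fix $h$ and $\eta$. Let $\gamma$ be small in terms of these, and let $\gamma'$ be
given by Lemma~\ref{weak}. Write $V^x$ for $V$ with the value at $x$ replaced by $b$, and put
$$\iota_V(x)=\hat\phi_{V^x}(x)^2/a.$$
This quantity does not depend on the value at the free site $x$. Let $C_2=2C_1^2(1+bC_1)^2$. For $\sigma\in[0,3]$ let
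$\cW(V,\sigma)$ be the set of free sites $x$ such that
\begin{equation}\label{window}
\frac{e^{-\sigma}\gamma'}{2C_hC_2}\le\iota_V(x)\le2C_he^{\sigma}\gamma\qquad\mbox{and}\qquad
\frac12\le\frac{\hat\phi_V(x)^2}{a\,\iota_V(x)}\le C_2.
\end{equation}
Let $\omega(V,\sigma,D)$ be the probability that a uniformly chosen $m$-subset of $\cW(V,\sigma)$ equals $D$. It is zero if there is no
such subset.

By Lemma~\ref{weak} there is a sequence $N_T\to\infty$ such that, with $\QQ$-probability at least $1-2\eta$, we have $V\in\cR$ and at
least $N_T$ free sites satisfy $\gamma'a\le\phi^2\le\gamma a$. We call such a $V$ \emph{typical} if also $E-ha\le\lambda\le E$.

\begin{lemma}[The choice is stable under resampling]\label{select}
There are $\gamma_1=c\gamma'$ and $\gamma_2=C\gamma$, with $c,C$ independent of $\gamma$, $\gamma'$ and $m$, such that the following holds.
Let $V$ be typical. Choose $\sigma$ uniformly in $[1,2]$, and then $D$ according to $\omega(V,\sigma,\cdot)$. With probability $1-o(1)$,
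uniformly in $V$:
\begin{itemize}
\item[(i)]\ $D$ lies in a set $S$ as in \eqref{setting}, with $n\to\infty$ and $\eps_x(D)\le n^{-1/4}$ for $x\in D$;
\item[(ii)]\ $\omega(V+W,\sigma,D)\ge(1-o(1))\,\omega(V,\sigma,D)$ for all perturbations $W$ that vanish outside $D$ and satisfy
$\lambda(V+W)\le E$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following consequence of Lemmas~\ref{linear}(b) and~\ref{tuning}. Suppose that $W$ vanishes outside $D$, that
$\theta_W$ is of order one, that $\eps_x(D)\le n^{-1/4}$, and that $\lambda((V+W)^x)\le E''$. Then
\begin{equation}\label{iota}
\iota_{V+W}(x)=\frac{\theta_W^2\,\phi(x)^2}{a\,\big(1+g_x(b-V(x))\big)^2}\,\big(1+O(n^{-1/4})\big),
\end{equation}
and the second condition in \eqref{window} holds for $V+W$. For $W=0$ the eigenvalue condition is automatic when $\gamma$ is
small, because $\lambda(V^x)\le\lambda+b\phi(x)^2$.

\emph{Step 1: the window is large.} Apply \eqref{iota} with $W=0$ to a set of $\min\{N_T,K\}$ of the sites in the definition of a
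typical $V$. By Lemma~\ref{linear}(a) and (d), most of them lie in $\cW(V,0)$. So $|\cW(V,0)|\to\infty$. By the last claim of
Lemma~\ref{tuning}, all but $O(1)$ sites of $\cW(V,3)$ have $\phi$ within a factor two of $\hat\phi_V/\theta_0$. These satisfy
$\gamma_1a\le\phi^2\le\gamma_2a$ for suitable $\gamma_1,\gamma_2$ as in the statement.

\emph{Step 2: its edges are thin.} This is a form of Borel's growth lemma. Let $f(\sigma)=\log|\cW(V,\sigma)|$, $\delta=f(\sigma)^{-2}$ and
$\eta'=f(0)^{-1/2}$. Suppose that $f(\sigma+\delta)$ or $f(\sigma-\delta)$ differs from $f(\sigma)$ by more than $\eta'$. Then $\sigma$ is within
$\delta$ of the point where the monotone function $f$ crosses some level $j\eta'$ with $|j\eta'-f(\sigma)|\le\eta'$. The set of such
$\sigma$ has measure at most
$$C\sum_{j\colon j\eta'\ge f(0)-1}(j\eta')^{-2}=o(1).$$
With $N=|\cW(V,\sigma)|$ we may thus assume that $|\cW(V,\sigma\pm\delta)|=(1+o(1))N$.

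Put $n=\min\{\lfloor N/2\rfloor,K\}$. Since $\log N\le dT^{1/20}$, we have $n^{-1/4}=o(\delta)$.

\emph{Step 3: the chosen sites stay in the window.} Up to an error $o(1)$ in total variation, $D$ can be generated as follows.
Draw a uniform $n$-subset $S$ of those sites of $\cW(V,\sigma-\delta)$ that have $\gamma_1a\le\phi^2\le\gamma_2a$. Then draw a uniform
$m$-subset $D$ of $S$. By Lemma~\ref{linear}(d), property (i) holds with probability $1-o(1)$, and we assume it from now on.

Let $W$ be as in (ii) and $V'=V+W$. Lemma~\ref{linear}(b) gives
\begin{equation}\label{theta}
\theta_W=\theta_0\big(1+O(n^{-1/4})\big).
\end{equation}
Changing one site of $D$ changes the sum in Lemma~\ref{linear}(c) by at most $C\gamma_2a$, whereas $y(E'')-y(E)\ge a/(2C_h)$. So
for small $\gamma$ we have $\lambda(V'^x)\le E''$ for all $x\in D$. Now \eqref{iota} and \eqref{theta} show that $D\subset\cW(V',\sigma)$.

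\emph{Step 4: few sites enter the window.} Suppose that $\cW(V',\sigma)\setminus\cW(V,\sigma+\delta)$ contains a set $S'$ of
$\lceil n^{3/4}\rceil$ sites. By the last claim of Lemma~\ref{tuning}, after discarding $O(1)$ of them we have
$\gamma_1a\le\phi^2\le\gamma_2a$ on $S'$. Moreover $\|\hat\phi_{V'}\|^2_{S\cup S'}=O(na)$. So Lemmas~\ref{linear} and~\ref{tuning} apply with
$S\cup S'$ in place of $S$.

In either application, all but $O(n^{1/2})$ sites have $\eps_x(D)\le\frac12n^{-1/4}$. Evaluating $\hat\phi_{V'}/\hat\phi_V$ at a site of
$S\setminus D$ that has this property in both, we see that \eqref{theta} also holds for $S\cup S'$. Now take a site $x\in S'$ with the
same property. By \eqref{iota}, $\iota_V(x)=\iota_{V'}(x)(1+O(n^{-1/4}))$, and the second condition in \eqref{window} holds for $V$.
Hence $x\in\cW(V,\sigma+\delta)$, a contradiction.

Thus $|\cW(V',\sigma)|\le(1+o(1))N$. With Step 3 this proves (ii).
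\end{proof}

\begin{proof}[of Proposition~\ref{key}]
A \emph{cylinder} $\mathcal C$ consists of a number $\sigma\in[1,2]$, an $m$-set $D$ of free sites, and the values of the potential
outside $D$. It contains all potentials that have these values and take values in $[b_0,b]$ on $D$. Call $\mathcal C$ good if it
contains a typical $V$ for which (i) and (ii) hold. In that case let $\underline\omega(\mathcal C)$ be the essential infimum of
$\omega(V',\sigma,D)$ over $V'\in\mathcal C$ with $\lambda(V')\le E$. Otherwise put $\underline\omega(\mathcal C)=0$.

Let $\QQ'$ be the measure whose density with respect to $\QQ$ is $\int_1^2\sum_D\underline\omega(\mathcal C)\,d\sigma$, where $\mathcal C$
is the cylinder with data $(\sigma,D)$ that contains $V$. Since $\sum_D\omega(V,\sigma,D)\le1$, we have $\QQ'\le\QQ$. By
Lemma~\ref{select},
\begin{equation}\label{rest}
(\QQ-\QQ')(E-ha\le\lambda\le E)\le3\eta\qquad\mbox{for large }T.
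\end{equation}
The measure $\QQ'$ is a mixture of the conditional laws $\PP(\,\cdot\mid\mathcal C)$ of good cylinders, restricted to
$\{\lambda\le E\}$. Under each of these laws the values on $D$ are independent.

Fix a good cylinder and a typical $V$ in it with (i), and write its other elements as $V+W$. Note that
$\lambda(V+W)\le\zeta$ if and only if $s\ge0$ in Lemma~\ref{linear}. By part (c) of that lemma, for $\zeta\in I$,
$$F\big(y(\zeta)/a-o(1)\big)\le\PP(\lambda\le\zeta\mid\mathcal C)\le F\big(y(\zeta)/a+o(1)\big),$$
where $F$ is the distribution function of the sum of the independent variables
$$X_x=\frac{W(x)\phi(x)^2}{a\,(1+g_xW(x))},\qquad x\in D.$$
The derivative of $X_x$ with respect to $W(x)$ is within a fixed factor of $\phi(x)^2/a\in[\gamma_1,\gamma_2]$. So Lemma~\ref{sums}
applies if we choose first $\gamma$ small and then $m$ large.

Take $y_*=y(E)/a-o(1)$, so that $F(y_*)\le\PP(\lambda\le E\mid\mathcal C)$, and assume $\eta<1/(2hC_h)$. For $x\in[-h,-1/h]$ we obtain
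$$\Big|\PP(\lambda\le E+xa\mid\mathcal C)-c_*e^{\tau(y(E+xa)-y(E))/a}\Big|\le2\eta\,\PP(\lambda\le E\mid\mathcal C).$$
The exponential is absolutely monotone in $x<0$, because $y'$ is.

Integrate over the cylinders, add the constant $(\QQ-\QQ')(\lambda<E-ha)$, and use \eqref{rest}. On $[-h,-1/h]$, the function
$p(E+xa)/p(E)$ is then within $5\eta$ of a function that is absolutely monotone on $(-\infty,0)$ and bounded by one. Letting
$T\to\infty$, then $\eta\to0$ and $h\to\infty$, completes the proof.
\end{proof}

\subsection{Analysis of the variational problem}\label{se.vari}

Partition $\Z^d$ into translates of $\Lambda$, called \emph{tiles}. A \emph{seam} is a cube of side $3L'$, with a corner in $L'\Z^d$,
that is not contained in a tile. Every set of diameter at most $L'$ lies in a tile or a seam. For a tile or seam $Q$ with
corner $z_Q$ put
$$\Psi_\beta(Q)=t\lambda(Q)+\beta\,\alpha(z_Q).$$
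Let $\rho=t\exp(-T^{3/4})$. Call $Q$ \emph{eligible} if $\rho\le|z_Q|\le t$. Let $Q_*$ minimise $\Psi_1$ among the eligible tiles, and
put $Z_t=z_{Q_*}$. The continuous function
$$\cN(v)=\kappa L^{-d}\,\EE\big(v-t\lambda(\Lambda)\big)_+^d$$
will describe the number of tiles with $\Psi_1\le v$.

Let $\bar E\le E^*$ be the $(L/\rho)^dT^{-1}$-quantile and $\bar v=t(\bar E-\delta_T/2)$. Then $\bar v=o(t)$, and \eqref{crude} gives
$$\cN(\bar v)\ge cL^{-d}T^{-1}(t\delta_T/\rho)^d\to\infty.$$
Counting lattice points, the expected number of eligible tiles with $\Psi_\beta\le v$ is
\begin{equation}\label{count}
(\beta^{-d}+o(1))\,\cN(v)+O(1/T),\qquad\mbox{uniformly in $v\le\bar v$ and $\beta\in[\tfrac12,2]$.}
\end{equation}
The tiles are independent and each contributes $o(1)$. Hence, uniformly in $v\in\R$,
\begin{equation}\label{min}
\PP\big(\Psi_1(Q_*)>v\big)=e^{-\cN(v)}+o(1),
\end{equation}
and the same holds if any one tile is left out.

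A tile contains $c(L/L')^d$ disjoint translates of a seam. So a seam has eigenvalue at most $E$ with probability at most
$C(L'/L)^dp(E)$, for $E<\bar E$. There are $O((L/L')^{d-1})$ seams per tile. The count \eqref{count} for seams is therefore
$o(\cN(v))+O(1/T)$. Likewise, the event $\mathcal E_t$ that all tiles and seams with $|z_Q|<\rho$ have $\lambda(Q)\ge\bar E$ has
probability $1-O(1/T)$.

Let $\cS_{t,\eps}$ be the event that $\Psi_{1+\eps}(Q_*)\le\bar v$ and that $\Psi_{1-\eps}(Q)>\Psi_{1+\eps}(Q_*)$ for all other eligible tiles
and seams. As in \cite{DX20}, it is the randomness of the positions that separates the best island from the rest.

\begin{lemma}\label{separate}
We have $\lim_{\eps\downarrow0}\limsup_{t\to\infty}\PP(\cS_{t,\eps}^{\rm c})=0$.
\end{lemma}

\begin{proof}
Fix $A>1$. Choose $v_j$ with $\cN(v_j)=j\sqrt\eps$ for $1\le j\le k=\lceil A/\sqrt\eps\rceil$, and put $v_0=-\infty$. By \eqref{count},
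the following hold for the eligible cubes, except with probability $O(A^2\sqrt\eps+e^{-A})+o(1)$. Some tile has $\Psi_1\le v_k$. No
seam has $\Psi_{1-\eps}\le v_k$. No tile has $\Psi_{1-\eps}\le v_j<\Psi_{1+\eps}$ for any $j$. No two tiles have their values of $\Psi_1$
in the same interval $(v_{j-1},v_j]$. Together these imply $\cS_{t,\eps}$.
\end{proof}

\begin{lemma}[Concentration]\label{conc}
Fix a small $\eps>0$. Almost surely, as $t\to\infty$ through times at which $\mathcal E_t\cap\cS_{t,\eps}$ occurs,
$$\nu_t^1\big\{x\colon\alpha(x-Z_t)\le5\eps\,\alpha(Z_t)\big\}\to1,$$
and eventually $|\log U(t)+\Psi_1(Q_*)|\le2\eps\,\alpha(Z_t)$.
\end{lemma}

\begin{proof}
Let $z$ maximise the ground state of $Q_*$. The solution started from $z$ has total mass at least $e^{-t\lambda(Q_*)}$ at time $t$.
Since $V\ge0$, the strong Markov property at $\tau_z$ and \eqref{shape} give, for large $t$,
\begin{equation}\label{lower}
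U(t)\ge e(0,z)\,e^{-t\lambda(Q_*)}\ge e^{-\Psi_{1+\eps/2}(Q_*)}.
\end{equation}

By the Borel--Cantelli lemma we may assume $\cG$. Paths that leave $B(0,t/2)$ contribute at most $e^{-ct}$ to $U(t)$. Classify
the other paths by the tile or seam $Q$ of least eigenvalue that they visit. Such a path stays in the set $\Omega$ obtained from
$B(0,t/2)$ by removing all tiles and seams of smaller eigenvalue. By Lemma~\ref{green}(b), we can apply Lemma~\ref{green}(a)
to $\Omega$ with $E=\min\{\lambda(Q),\bar E\}-2e^{-3T}$.

Let $u_Q(t,x)$ be the contribution of these paths to $u(t,x)$. A path may wait at its endpoint, so $u_Q(s,x)\ge cu_Q(t,x)$ for
$s\in[t,t+1]$. Therefore
\begin{align*}
e^{tE}u_Q(t,x)&\le C\int_0^\infty e^{sE}u_Q(s,x)\,ds\le C\sum_{z\in Q\cap\Omega}G^E_\Omega(0,z)\,G^E_\Omega(z,x)\\
&\le\exp\big\{CL-(1-\eps)\alpha(z_Q)-\tfrac12\alpha(x-z_Q)\big\}.
\end{align*}
Sum over $Q$ and $x$, and compare with \eqref{lower}. Relative to $U(t)$, the cubes with $\lambda(Q)\ge\bar E$ contribute at most
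$e^{CL-t\delta_T/2}$. The remaining cubes other than $Q_*$ contribute at most $e^{CL-\eps\alpha(Z_t)/2}$. The same bound holds for $Q_*$
and the sites with $\alpha(x-Z_t)>5\eps\alpha(Z_t)$. As $L=o(\rho)$, both claims follow.
\end{proof}

By Lemmas~\ref{separate} and~\ref{conc}, it remains to find the limit laws of $Z_t$ and $\Psi_1(Q_*)$.

\subsection{Proof of the form of all scaling limits}\label{se.all}

We drop the index $k$ and pass to subsequences freely. We have $\rho\le|Z_t|=o(t)$ in probability. So we may assume
$\rho/T\le r=o(t)$, since otherwise Theorem~\ref{all} holds with $\Theta=\infty$ or $\Theta=0$.

Put $a=r/t$ and $q=(L/r)^d$, and let $E$ be the $q$-quantile. By Helly's theorem we may assume that
$$\mu_t(x):=p(E+xa)/q\to\mu(x),\qquad\cN(tE+rx)=\kappa\int(x-x')_+^d\,d\mu_t(x')\to N(x)$$
at continuity points, where $\mu$ and $N$ have values in $[0,\infty]$. By Proposition~\ref{key}, $\mu(x)=\int e^{\tau x}\varpi(d\tau)$ for
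$x<x_*$. Also $N=\infty$ on $(x_*,\infty)$, and $N(x)\ge\kappa x_+^d$.

Let $A$ be a compact box that does not contain the origin, and let $x_1<x_*$. Summing over the tiles and using \eqref{min},
\begin{equation}\label{winner}
\PP\big(Z_t/r\in A,\ \lambda(Q_*)\le E+x_1a\big)=\int_Adz\int_{-\infty}^{x_1}e^{-\cN(tE+rx+r\alpha(z))}\,d\mu_t(x)+o(1).
\end{equation}
If $Z_t/r\in A$ and $\lambda(Q_*)>E+x_1a$, then $\Psi_1(Q_*)>tE+r(x_1+\min_A\alpha)$. By \eqref{min} and the lower bounds on $N$, the
limiting probability of this tends to zero as $x_1\uparrow x_*$.

Suppose first that $\mu(-\infty)=0$. Then we can pass to the limit in \eqref{winner}. Substituting $v=x+\alpha(z)$, the limit law of
$Z_t/r$ has on $\R^d\setminus\{0\}$ the density
\begin{equation}\label{density}
z\mapsto\int_{(0,\infty)}e^{-\tau\alpha(z)}\Big(\int_{-\infty}^{x_*}\tau e^{\tau v-N(v)}\,dv\Big)\,\varpi(d\tau).
\end{equation}
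Since $e^{-\tau\alpha(z)}$ is proportional to the density of $Y/\tau$, this is a mixture of dilations of $Y$. The remaining mass lies
at $0$ and $\infty$. So $Z_t/r\Rightarrow\Theta Y$ with $\Theta$ independent of $Y$.

Now suppose that $\mu(-\infty)>0$, and let $0<\eta<\mu(-\infty)$. Apply Proposition~\ref{key} again, centred at the $\eta q$-quantile
$E_\eta$. The new limit is absolutely monotone and bounded on $\R$. It is therefore a positive constant, and
$\cN(tE_\eta)\to\infty$. So the right side of \eqref{winner} is at most $\eta|A|+o(1)$. As $\eta$ is arbitrary, the limit law of $Z_t/r$
is carried by $\{0,\infty\}$. This completes the proof of Theorem~\ref{all}.

\subsection{Proof of the scaling limit theorem}\label{se.main}

For integers $j\in[T/2,3dT]$ let $E(j)$ be the $L^de^{-j}$-quantile, and put $a_j=E(j-1)-E(j)\le E^*$. We claim that
\begin{equation}\label{slow}
a_{j+1}\ge(1-o(1))\,a_j,\qquad\mbox{uniformly over $j$ with }a_j\ge e^{-T}.
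\end{equation}
Let $\mu$ be any subsequential limit of $e^jL^{-d}p(E(j)+xa_j)$. It is at most $1$ for $x<0$, and lies in $[1,e]$ for $0<x<1$. By
Proposition~\ref{key} it is continuous and log-convex on $(-\infty,1)$. Hence $\mu(0)=1$ and $\mu(x)\ge e^x$ for $x<0$. In particular
$\mu(x)>1/e$ for $x>-1$, which gives \eqref{slow}.

By \eqref{crude}, some $j\le T/2+C\log L$ has $a_j\ge\delta_T/T$. Iterating \eqref{slow} gives $e^{-o(T)}\le a_j\le1$ for
$2T/3\le j\le3dT$. On this range the downward steps of $\log a_j$ add up to $o(T)$. So the upward steps do too, and
\begin{equation}\label{variation}
\sum_j\big|\log(a_{j+1}/a_j)\big|=o(T).
\end{equation}
By the Hardy--Littlewood maximal inequality there is $\eps_T\to0$ such that all but $o(T)$ of the integers $j\in[T,5dT/2]$ satisfy
\begin{equation}\label{regular}
\big|\log(a_{j+i}/a_j)\big|\le\eps_T|i|\qquad\mbox{whenever }2T/3\le j+i\le3dT.
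\end{equation}
Call these $j$ \emph{regular}. Along regular $j$ we have $E(j+i)=E(j)-(i+o(1))a_j$ for each fixed $i$. So any limit $\mu$ as above is
finite, log-convex and equal to $e^x$ at all integers. Hence $\mu(x)=e^x$ for all $x$.

We now translate levels into times. Put $s_j=j/d-\log a_j$. The intervals with endpoints $s_j$ and $s_{j+1}$, for
$T\le j\le5dT/2$, cover $[T,2T]$. By \eqref{variation}, those with irregular $j$ have total length $o(T)$. Let $\cT$ be the set of
$t$ for which $\log t$ lies in such an interval with regular $j$, where $T=T(t)$. It has logarithmic density one. For $t\in\cT$ take
the least such $j$ and put
$$r_t=ta_j,\qquad E_t=E(j)-a_j\log(r_t^de^{-j}).$$
The logarithm is bounded. For $t\notin\cT$ put $r_t=t/\log(2+t)$ and $E_t=0$. Then $r_t=t^{1-o(1)}$ and $r_t=o(t)$.

Along $\cT$ we have
$$(r_t/L)^d\,p(E_t+xr_t/t)\to e^x,\qquad\cN(tE_t+r_tx)\to\kappa\,d!\,e^x.$$
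The second limit follows from the first by dominated convergence. Indeed, for $i\ge1$ the interval $[E(j+i+1),E(j+i))$ has
rescaled mass $O(e^{-i})$, and by \eqref{regular} it lies within rescaled distance $O(ie^{\eps_Ti})$ of $E_t$. The energies below
$E(3dT)$ contribute at most $Ct^de^{-3dT}=o(1)$ to $\cN$.

The computation \eqref{winner}--\eqref{density} now applies with $\varpi=\delta(1)$. It shows that the pair
$\big(Z_t/r_t,(\Psi_1(Q_*)-tE_t)/r_t\big)$ converges in law, with limiting density
$$(z,v)\mapsto e^{-\alpha(z)}\,e^v\exp\{-\kappa\,d!\,e^v\}.$$
This is the density of $(Y,-X)$. Theorem~\ref{main} follows from Lemmas~\ref{separate} and~\ref{conc}.

\subsection{Proof of the almost sure scaling limit theorem}

It suffices to treat countably many bounded $\Phi$ that are Lipschitz for the Prokhorov metric. Fix such a $\Phi$, and let $f_t$
be one of
$$\Phi(\delta(Z_t/r_t)),\qquad\one_{\cS_{t,\eps}^{\rm c}},\qquad\one\{|Z_t|>Ar_t\}.$$
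It depends only on the potential in $\{\rho/2\le|z|\le2t\}$. So if $\log t$ and $\log t'$ lie in $[T,2T)$ and differ by more than
$T^{3/4}+2$, then $f_t$ and $f_{t'}$ are independent. For $\beta\in[1,2]$, the variance of $T^{-1}\int_T^{\beta T}f_{e^s}\,ds$ is therefore
$O(T^{-1/4})$, which is summable over the powers of two. Using rational $\beta$, we conclude that the logarithmic average of
$f_t-\EE f_t$ tends to zero almost surely.

The logarithmic average of $\one_{\mathcal E_t^{\rm c}}$ also tends to zero almost surely, because $\PP(\mathcal E_t^{\rm c})=O(1/T)$. On
$\mathcal E_t\cap\cS_{t,\eps}\cap\{|Z_t|\le Ar_t\}$, Lemma~\ref{conc} gives
$$\big|\Phi(\nu_t^{r_t})-\Phi(\delta(Z_t/r_t))\big|\le C\eps A+o(1).$$
Finally $Z_t/r_t\Rightarrow Y$ along $\cT$. Let $\eps\to0$, using Lemma~\ref{separate}, and then $A\to\infty$. This proves
Theorem~\ref{surely}.

\subsection{Proof of the existence of exceptional times}\label{se.example}

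The potential $V$ will take the values $1>v_1>v_2>\cdots\to0$, with $\PP(V(0)\le v_k)=q_k\downarrow0$ and $v_1=q_1=\frac12$. For all
laws of this kind, $\alpha$ lies between two fixed multiples of $|\cdot|$, by monotonicity in the potential. Suppose that $v_k$ and
$q_k$ have been chosen. The constants $c_k,C_k$ below do not depend on $q_{k+1}$ or on later choices.

For a finite set $D$ let $G_D$ be the restriction to $D$ of the Green's function of the walk, which is infinite if $d=2$. By the
Birman--Schwinger principle, $-\Delta-w\one_D$ has a negative eigenvalue on $\ell^2(\Z^d)$ if and only if $w\|G_D\|>1$. In that case we
say that $D$ \emph{binds}. Choose $w\in(v_k/2,v_k)$ with $w\|G_D\|\ne1$ for all finite $D$, and put $v_{k+1}=v_k-w$.

Large cubes bind. Let $j$ be the least size of a binding set. Up to translation, only finitely many sets of size $j$ bind.
Otherwise a sequence of them would split into smaller sets of fixed shapes at diverging distances, and each of these has
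$w\|G_D\|<1$.

Choose a large power of two $T=T_k$ and put $q_{k+1}=e^{-3dT/(2j)}$. At the next stage we require $q_{k+2}\le q_{k+1}^{j+1}$.

If $\lambda(\Lambda)<v_k$, then $\Lambda$ contains a value below $v_{k+1}$, or more than $j$ sites with value $v_{k+1}$, or a binding set of
$j$ such sites. Conversely, a binding set of such sites inside a large fixed box with $V\le v_k$ gives $\lambda(\Lambda)\le v_k-c_k$.
Hence
\begin{equation}\label{plateau}
c_kL^dq_{k+1}^j\le p(v_k-c_k)\le\PP(\lambda(\Lambda)<v_k)\le C_kL^dq_{k+1}^j.
\end{equation}
Once the whole law is constructed, define $t=t_k$ by $t^dL^{-d}\,\EE(v_k-\lambda(\Lambda))_+^d=1$. By \eqref{plateau},
$c_k\le te^{-3T/2}\le C_k$. So $T$ is the power of two associated with $t$, and $\cN(tv_k)=\kappa$.

By \eqref{min}, the event $\Psi_1(Q_*)\le tv_k$ has probability tending to $1-e^{-\kappa}$. On this event $\lambda(Q_*)<v_k$. By
\eqref{plateau}, the expected number of tiles with $\lambda(Q)<v_k$ and $|z_Q|\le\eps_kt$ is at most $C_k\eps_k^d$. Choose $\eps_k$,
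independently of $T$, so that this is at most $1/k$.

Put $\eta_k=\eps_k/(kC_k)$. If $T$ is large, then with probability at least $1-1/k$ the eligible tile closest to the origin has
$\Psi_1\le t(v_k+\eta_k)$, because it contains a large box with $V\le v_k$. By \eqref{plateau}, the expected number of tiles with
$\lambda(Q)<v_k$ and $tv_k<\Psi_1(Q)\le t(v_k+\eta_k)$ is at most $C_k\eta_k$. So on the complementary event $\Psi_1(Q_*)>tv_k$ we have,
up to probability $o(1)$, that $\lambda(Q_*)\ge v_k$ and hence $\alpha(Z_t)\le\eta_kt$.

Altogether, along $t=t_k$,
$$\PP\big(|Z_t|\ge\eps_kt\big)\to1-e^{-\kappa},\qquad\PP\big(|Z_t|\le C\eps_kt/k\big)\to e^{-\kappa}.$$
The mass thus lies on one of two scales whose ratio diverges, each with positive probability. No rescaling can give the
limit $\delta(cY)$ with $c>0$. By Remark~\ref{unique}, this proves Theorem~\ref{example}.

\section{Concluding remarks}

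On the scale of the distance from the origin, a bounded potential in dimension $d\ge2$ always has one relevant island, in
the sense of \cite{LM12}. Up to a dilation, the law of its position depends on the potential only through the Lyapunov norm.

The theorems do not give a closed formula for $r_t$, and they do not characterise the potentials for which the exceptional set
is empty. Both questions depend on the tail of the potential, about which we have assumed nothing. We also do not know which
laws can occur for $\Theta$.

The proof of Lemma~\ref{weak} breaks down in dimension one, where there is no room for parallel tubes. The lower bound on the
potential enters through \eqref{harnack} and \eqref{shape}, so hard obstacles are not covered.

\end{document}
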